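\documentclass[11pt]{article}
\usepackage[a4paper,margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{corr}{Corollary}[section]
\newtheorem{question}{Question}[section]
\newtheorem{defi}{Definition}[section]
\newtheorem{exam}{Example}[section]
\newtheorem{rem}{Remark}[section]
\newcommand{\sg}{\sigma}
\newcommand{\bt}{\beta}
\newcommand{\gm}{\gamma}
\newcommand{\vp}{\varphi}
\DeclareMathOperator{\slk}{sl}
\DeclareMathOperator{\lk}{lk}
\DeclareMathOperator{\tr}{tr}

\title{\large\bf STRONGLY QUASI-POSITIVE LINKS\\[1mm]
AND BRAID REPRESENTATIONS OF MINIMAL INDEX}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{quote}\small
{\bf Abstract.} We show that every strongly quasi-positive link is the closure of a strongly quasi-positive braid on the minimal number of strands. This answers a question of Rudolph, which Stoimenow had settled for braid index 3. We also show that a braid whose transverse closure is strongly quasi-positive becomes strongly quasi-positive after conjugations and exchange moves alone. Finally, we combine this with the Burau representation to find a transverse link for which Bennequin's inequality is exact, but which is not transversely strongly quasi-positive. This disproves the transverse form of a conjecture of Ito and Kawamuro.
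\end{quote}

\tableofcontents

\section{Introduction}

Many classes of links are defined by the existence of a braid representation of some special shape. The class studied here comes from Rudolph's work on algebraic curves \cite{Ru}. A word in the band generators of the braid group spans a Seifert surface, with one disk for each strand and one half-twisted band for each letter. If all bands are positive, the surface is called \emph{quasi-positive}, and the braid and its closure are called \emph{strongly quasi-positive}. The definition puts no limit on the number of strands. Rudolph asked whether one can always use the least conceivable number, the braid index $b(L)$.

\begin{question}\label{q1}
Is every strongly quasi-positive link $L$ the closure of a strongly quasi-positive braid on $b(L)$ strands?
\end{question}

The analogous questions for positive braids and for band representations of minimal genus have negative answers already at braid index 4 (see \cite[\S1]{St} and \cite{HS}). For quasi-positive braids, Hayden \cite{Ha} gave a positive answer. His argument uses that exchange moves preserve quasi-positivity. They do not preserve strong quasi-positivity (example \ref{ex}).

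Question \ref{q1} was answered for $b(L)=3$ by Stoimenow \cite[theorem 1.1]{St}. Hamer, Ito and Kawamuro \cite{HIK} treated strongly homogeneous links and the knots up to 12 crossings, and minimal string surfaces for further families are found in \cite{St2}. Recently, Kegel and Ren \cite{KR} proved that strong quasi-positivity is decidable, and Iida and Suzuki \cite{IS} proved that it is equivalent to exactness of Bennequin's inequality. Neither result gives a strongly quasi-positive braid of minimal index. We settle the question in general, and for each surface separately.

\begin{theorem}\label{thmin}
Every strongly quasi-positive link $L$ is the closure of a strongly quasi-positive braid on $b(L)$ strands. More precisely, every quasi-positive surface with boundary $L$ is isotopic to the surface of a positive band word on $b(L)$ strands.
\end{theorem}

In particular this applies to all positive links \cite{Ru2}. Together with \cite{IS}, it proves the conjecture of Ito and Kawamuro stated as \cite[conjecture 2.1]{HIK}. Here $\chi(L)$ is the maximal Euler characteristic of a Seifert surface, and $[\bt]$ is the exponent sum.

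\begin{corr}\label{cor}
Let $\bt$ be a braid on $n=b(L)$ strands with closure $L$. Then the following are equivalent:
\begin{enumerate}
\item[1)] $[\bt]-n=-\chi(L)$,
\item[2)] $L$ is the closure of a strongly quasi-positive $n$-braid,
\item[3)] every Seifert surface of $L$ with Euler characteristic $\chi(L)$ is isotopic to the surface of a positive band word on $n$ strands.
\end{enumerate}
\end{corr}

Theorem \ref{thmin} follows from a statement about braids on any number of strands. The closure of a braid $\bt$ determines a transverse isotopy class $T(\bt)$ in the standard contact 3-sphere. We call this class \emph{strongly quasi-positive} if it equals $T(w)$ for a positive band word $w$, on a possibly different number of strands.

\begin{theorem}\label{thex}
Let $\bt\in B_n$, and assume $T(\bt)=T(w)$ for a positive band word $w$. Then conjugations and exchange moves carry $\bt$ to a positive band word $w'$ on $n$ strands. One can choose $w'$ so that the surfaces of $w$ and $w'$ are isotopic.
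\end{theorem}

One may hope that it suffices to assume that Bennequin's inequality is exact for $\bt$. This is true for 3-braids \cite[corollary 1.10]{IK3}. Ito and Kawamuro conjectured \cite[conjecture 1]{IK3} that every transverse link $T$ has a band representation with $\frac12(-\chi(T)-\slk(T))$ negative bands, which would imply it in general. The theorem of \cite{IS} leaves this open, since the isotopy found there need not be transverse. Theorem \ref{thex} supplies the obstruction needed for a counterexample.

\begin{theorem}\label{thcx}
There is a pure 6-braid $\bt$ with $\slk(\bt)=-\chi(\hat\bt)=20$ such that $T(\bt)$ is not strongly quasi-positive.
\end{theorem}

The link $\hat\bt$ has six components, so $\bt$ has minimal index, and $\hat\bt$ is a strongly quasi-positive link by corollary \ref{cor}. Thus theorem \ref{thmin} does not extend to \emph{all} minimal braids, even up to transverse isotopy.

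The proof of theorem \ref{thex} uses the braid foliations of Bennequin \cite{Be} and Birman--Menasco \cite{BM,BM2}. Their moves remove the ends of a certain graph on the Seifert surface (\S\ref{Sred}); such arguments were applied to band surfaces in \cite{IK3}. The difficulty lies in the cycles of this graph, which are the counterpart of the negative annuli in \cite{IS}. In \S\ref{Sarc} we exclude them, by carrying the cocores of the bands through the transverse isotopy and then laying them into the pages. The staircase approximation of Legendrian fronts used for this is known from \cite{Ru3,BI}, and related constructions occur in \cite{DP2,Ha2}. What we add is a way to perform it in the complement of a prescribed closed braid. Theorem \ref{thcx} is proved in \S\ref{Sex}.

\section{Preliminaries, basic definitions and conventions}

Links and surfaces are oriented. Seifert surfaces have no closed components, but may be disconnected. An isotopy of surfaces is ambient and may move the boundary.

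\subsection{Braids and band words}\label{Sbr}

Place the points $1,\dots,n$ counterclockwise on a circle. The \emph{band generator} $\sg_{ij}=\sg_{ji}\in B_n$ is the counterclockwise half twist about the chord from $i$ to $j$. Words are read from left to right. With $\sg_i=\sg_{i,i+1}$, we have
\begin{equation}\label{band}
\sg_{i,j+1}=\sg_j\sg_{ij}\sg_j^{-1}\qquad(i<j).
\end{equation}
(The generators of \cite{St} are conjugate to these by the half twist of all strands.) A band word $w$ of length $k$ spans a surface $F(w)$ with $n$ disks and $k$ bands. The word is \emph{positive} if no inverse occurs in it.

We use the \emph{exchange move} with weighted strands. Let $p,q\ge1$ and $p+q\le n$. Let $U$ involve only the first $n-q$ strands, let $V$ involve only the last $n-p$ strands, and let $\tau$ be a full twist of either sign on the $n-p-q$ middle strands. The move replaces $UV$ by $U\tau V\tau^{-1}$.

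\subsection{Transverse links}

Write the points of $S^3\subset\mathbb C^2$ as $(\sqrt\rho\,e^{i\theta},\sqrt{1-\rho}\,e^{i\vp})$ with $0\le\rho\le1$, and put
\[
\alpha=\rho\,d\theta+(1-\rho)\,d\vp,\qquad \xi=\ker\alpha,\qquad R=\partial_\theta+\partial_\vp .
\]
Then $\xi$ is the standard contact structure, $\alpha(R)=1$, and $(\rho,\theta,\vp)$ are positively oriented coordinates. The \emph{axis} is $A=\{\rho=0\}$, and we set $A'=\{\rho=1\}$. The \emph{pages} are the disks $\theta=\mathrm{const}$, each bounded by $A$ and centered on $A'$.

A \emph{closed braid} is a link in $S^3\setminus A$ on which $d\theta>0$. When shrunk towards $A'$, it becomes positively transverse to $\xi$, and this defines $T(\bt)$. Its self-linking number is $\slk(\bt)=[\bt]-n$. Bennequin's inequality \cite{Be} states that $\slk(\bt)\le-\chi(\hat\bt)$. For a positive band word $w$ we have $\slk(w)=-\chi(F(w))$. Hence $w$ has maximal self-linking number, and $F(w)$ has maximal Euler characteristic and is incompressible.

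We need the following consequence of the solution of Jones's conjecture.

\begin{theorem}[{\cite{DP,LM}; see \cite[\S3]{Ha} for this formulation}]\label{thJ}
Braids on $b(L)$ strands with closure $L$ have the maximal self-linking number of $L$. Conversely, if a braid $\bt$ with closure $L$ has maximal self-linking number, then $T(\bt)=T(\bt')$ for some braid $\bt'$ on $b(L)$ strands.
\end{theorem}

\subsection{Braid foliations}

We refer to \cite{BF,IK} for details. The pages induce a singular foliation on a Seifert surface $F$ of a closed braid $\hat\bt$. We call $F$ \emph{tiled} if it meets $A$ transversely in points with radial neighborhoods (\emph{vertices}), its tangencies with pages are \emph{saddles} in distinct pages, and no leaf is closed.

A vertex is positive if the coorientation of $F$ there is $d\vp$, and a saddle is positive if it is $d\theta$. Orient the leaves so that positive vertices are sources and negative vertices are sinks. Then the leaves point outward along $\partial F$. Every regular leaf runs from a positive vertex to a negative vertex or to $\partial F$.

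Let $e_\pm$ and $h_\pm$ be the numbers of vertices and saddles of each sign. Then
\[
n=e_+-e_-,\qquad [\bt]=h_+-h_-,\qquad \chi(F)=e_++e_--h_+-h_- .
\]
With Bennequin's inequality, this gives
\begin{equation}\label{count}
2(h_--e_-)=-\chi(F)-\slk(\bt)\ge0 .
\end{equation}
If $e_-=h_-=0$, the foliation exhibits $F$ as $F(w')$ for a positive band word $w'$ conjugate to $\bt$. The vertices give the disks and the saddles give the bands.

\begin{defi}
The graph $G(F)\subset F$ consists of the negative vertices and one edge for each negative saddle, formed by its two outgoing separatrices. Each end of an edge is a negative vertex or a point of $\partial F$. Points of the latter kind have valence 1.
\end{defi}

We say that a saddle is \emph{joined} to a vertex if one of its separatrices ends there. The next two lemmas are due to Birman and Menasco. We recall the proof of the first, to make plain that it needs no assumption on the rest of the foliation.

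\begin{lemma}[{cf.\ \cite[theorem 2.1]{BF}, \cite{IK2}}]\label{lchange}
Let $v$ be a negative vertex of a tiled surface $F$.
\begin{enumerate}
\item[(a)] Saddles of both signs are joined to $v$.
\item[(b)] Suppose two saddles that are consecutive around $v$ are positive. Then an isotopy of $F$, moving $\partial F$ through closed braids, replaces them by two positive saddles of which only one is joined to $v$. The new surface is tiled and has the same graph $G$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) In a regular page, the leaf $\ell$ at $v$ starts at a positive vertex $x$ and separates the page. At a saddle, $\ell$ meets another leaf, which lies on its left or on its right according to the sign of the saddle. Afterwards the leaf at $v$ starts at the initial vertex of that other leaf. So in the linear order of $A\setminus\{v\}$, the point $x$ moves one way at positive saddles and the other way at negative ones. It returns after a full turn. There is at least one saddle, since $F$ has no sphere component.

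(b) Let the saddles occur at $\theta_1<\theta_2$ and move $x$ from $x_0$ to $x_1$ and then to $x_2$. Between these times $\ell$ divides the page into a side containing $x_0$ and a side containing $x_2$, and nothing crosses $\ell$. Postpone all that happens on the first side until after $\theta_2$, and advance all that happens on the second side to before $\theta_1$. Then the two saddles can be merged into a six-pronged saddle, with incoming prongs from $x_0,x_1,x_2$. Such a saddle splits into two positive saddles in three ways. In each, exactly one outgoing prong is joined to both saddles. Choose a splitting in which this is not the prong going to $v$. The negative saddles and their outgoing separatrices are only shifted in $\theta$.
\end{proof}

\begin{lemma}[{\cite{BM,BM2}; see \cite[theorem 2.2]{BF} and \cite{IK2}}]\label{lexch}
Let $v$ be a negative vertex of a tiled surface $F$ that is joined to exactly two saddles. Then $F$ is isotopic to a tiled surface whose boundary is obtained from $\partial F$ by braid isotopy and at most one exchange move. In the new foliation, $v$ and the two saddles have disappeared, and the two positive vertices adjacent to $v$ have merged. The rest of the foliation is unchanged.
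\end{lemma}

Here the two families of leaves at $v$ cut off $p$ and $q$ points of the braid, on the sides facing away from each other. These are the weights of \S\ref{Sbr}. If one of them is zero, a braid isotopy suffices.

\section{Legendrian arcs in the complement of a closed braid}\label{Sarc}

The aim of this section is the following.

\begin{prop}\label{pforest}
Assume $T(\bt)=T(w)$ for a positive band word $w$. Then a closure of $\bt$ bounds a tiled surface $F$, isotopic to $F(w)$, such that $G(F)$ has no cycle.
\end{prop}

\subsection{A position for the braid}

\begin{lemma}\label{lpos}
Every braid $\bt$ has a closure $L\subset S^3\setminus(A\cup A')$ on which $d\theta>0$ and $d\vp>0$. This link is positively transverse to $\xi$ and represents $T(\bt)$.
\end{lemma}

\begin{proof}
View $\bt$ as a motion of $n$ points in a disk with polar angle $\vp$, starting on a circle about the center. To perform $\sg_i^{\pm1}$, let the $i$-th point overtake the next one on the inner or outer side, and then move the two points back into the vacant places, one after the other. Each backward move crosses a sector free of other points. It can therefore be replaced by a move radially inward, forward around the center, and radially outward. In the same way, each point can make one extra full turn without changing the braid.

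Now $\vp$ is non-decreasing, with positive total increment on each component of the closure. Average it, with small weight, with a linear function of $\theta$ having the same increment. This makes $d\vp>0$. Both inequalities persist when the link is shrunk radially towards $A'$, and they imply $\alpha>0$.
\end{proof}

\subsection{Untwisted arcs}

Let $L$ be positively transverse to $\xi$, and let $\gm$ be an arc meeting $L$ exactly in its ends.

\begin{defi}
The arc $\gm$ is \emph{admissible} if there is a 1-form $\lambda$ along $\gm$ that vanishes on the tangent of $\gm$, is positive on $R$, and is positive on $L$ at both ends.

Write $-\ker\lambda$ for the plane field cooriented by $-\lambda$. A Seifert surface $F$ of $L$ containing $\gm$ is \emph{untwisted} along $\gm$ if $TF|_\gm$ is homotopic to a field nowhere equal to $-\ker\lambda$. The homotopy is relative to the ends, and through cooriented planes tangent to $\gm$.
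\end{defi}

The planes tangent to $\gm$ at a point form a circle, from which we have removed one point. At the ends, $TF$ contains the tangent of $L$ and so differs from $\pm\ker\lambda$. Hence being untwisted determines the framing of $\gm$ by $F$.

The possible forms $\lambda$ form a convex set. So the notion does not depend on $\lambda$. It is also preserved when $\gm$ moves through admissible arcs and $F$ is carried along by an ambient isotopy fixing $L$. A Legendrian arc is admissible, with $\lambda=\alpha$.

\begin{lemma}\label{lcocore}
Let $L$ be a transverse link in the class $T(w)$, with $w$ positive. Then $L$ bounds a surface $F$, isotopic to $F(w)$, which is cut into disks by disjoint Legendrian arcs $\gm_1,\dots,\gm_k$ and is untwisted along them.
\end{lemma}

\begin{proof}
A transverse isotopy extends to a contact isotopy of $S^3$ \cite[theorem 2.6.12]{Ge}. So it suffices to treat one representative of $T(w)$.

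Place the closure of $w$ $C^1$-close to the circle $\{\rho=\frac12,\ \vp=0\}$. Arrange that the two edges of each band cross in the projection to the $(\theta,\vp)$-torus, and that the cocore of the band is the segment in the $\rho$-direction joining them. These segments are Legendrian and cut $F(w)$ into disks.

The crossing is positive. So we may take the lower and the upper edge to have $(\theta,\vp)$-directions $(1,0)$ and $(1,-\varepsilon)$, with $\varepsilon>0$ small. Along the cocore, $TF$ is oriented by $\partial_\rho$ and a vector running linearly from $(-1,0)$ to $(1,-\varepsilon)$. The plane $-\xi$ is oriented by $\partial_\rho$ and $(\rho-1,\rho)$. The first vector never has positive $\vp$-component, so $TF\ne-\xi$ along the cocore.
\end{proof}

\subsection{Staircases}

\begin{lemma}\label{lstair}
Let $L$ be as in lemma \ref{lpos}, and let $\gm_1,\dots,\gm_k$ be disjoint Legendrian arcs meeting $L$ exactly in their ends. With $L$ fixed, they can be moved through disjoint admissible arcs so that each becomes a chain $c_0\cup\dots\cup c_m$, $m\ge1$, of the following kind. Each $c_i$ is an arc in a page, and all these pages are distinct. Consecutive arcs $c_i$ meet at a point of $A$, near which they are radial. The chains meet $A$ nowhere else.
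\end{lemma}

\begin{proof}
Away from $A\cup A'$, an arc with ends on $L$ is admissible whenever its tangent satisfies
\begin{equation}\label{cone}
d\theta\cdot d\vp\le0 .
\end{equation}
Indeed, $R$, the tangent of $L$ and their convex combinations all have $d\theta>0$ and $d\vp>0$. We will keep \eqref{cone} throughout. Corners are understood to be rounded.

After a small Legendrian isotopy, the arcs miss $A\cup A'$, and their projections to the $(\theta,\vp)$-torus (\emph{fronts}) are generic. They have finitely many cusps, none at the ends, and transverse double points with each other and with the projection of $L$. The slope of a front is
\[
d\vp/d\theta=-\rho/(1-\rho).
\]
Call a strand \emph{higher} than another if it has larger $\rho$. Where two fronts cross or meet in a cusp, the higher one is thus the steeper one.

Put $u=\theta-\vp$ and $s=\theta+\vp$. Between cusps a front is a graph $s=s(u)$ with $|ds/du|<1$. The projection of $L$ has $|du|<|ds|$.

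\smallskip\noindent{\bf Step 1.}
Approximate each front by a staircase of short \emph{vertical} ($\theta$ constant) and \emph{horizontal} ($\vp$ constant) steps, which is again a graph over $u$ between cusps. Keep the ends, cusps and crossing points, and observe three rules.
\begin{itemize}
\item At a crossing, a strand of a front is vertical if it is the higher strand, and horizontal if it is the lower one. This also applies when the other strand belongs to $L$, which is left unchanged.
\item At a cusp, the higher branch is vertical and the lower branch is horizontal.
\item The first and last steps are vertical.
\end{itemize}
At a cusp or a crossing of two fronts, the higher branch is the steeper one. We can therefore begin the two staircases on the sides facing away from each other, and keep them there until they first return to the fronts. Elsewhere we choose the steps so fine that disjoint parts of the projection stay disjoint. We also arrange that different vertical steps have different $\theta$, and different horizontal steps have different $\vp$.

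Now move each front to its staircase, linearly in $s$, keeping $u$ and $\rho$ fixed at every point of the arc. No new double point of two fronts appears, by the choice just made. None appears with $L$ either, because a curve with $|du|<|ds|$ meets a graph with $|ds/du|\le1$ locally at most once. The old double points keep their heights. So this is an isotopy of disjoint arcs whose interiors miss $L$.

It respects \eqref{cone}. At a cusp the tangent remains $\pm\partial_\rho$. At any other corner, the two tangents project into the same closed quadrant, so rounding is harmless.

\smallskip\noindent{\bf Step 2.}
A horizontal step is the lower strand at all its crossings. Hence the sector beneath it, which lies in a disk $\vp=\mathrm{const}$ and reaches down to $A$, meets no other part of $L$ or of the arcs. These sectors are disjoint.

Push each horizontal step across its sector, by multiplying $\rho$ with a factor decreasing from 1 to 0 and inserting radial segments at its ends. The new corners lie in a page or in the disk $\vp=\mathrm{const}$, so \eqref{cone} is kept. No arc doubles back on itself. This needs checking only at a cusp, where the arc descends from the vertical to the horizontal branch, and the radial segment continues this descent.

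In the end each horizontal step is replaced by two radii meeting on $A$. Near $A$ the arcs stay in a disk $\vp=\mathrm{const}$, and we can use $\lambda=d\vp$. Each vertical step, together with its adjacent radii, is an arc $c_i$ in a page.
\end{proof}

\subsection{The proof of proposition \ref{pforest}}

Choose $L$ by lemma \ref{lpos}, and $F$ and the $\gm_j$ by lemma \ref{lcocore}. Move the $\gm_j$ as in lemma \ref{lstair}, carrying $F$ along. Then $F$ is still untwisted along them.

\smallskip\noindent{\bf Step 1. The foliation near the arcs.}
Along a chain $\gm=c_0\cup\dots\cup c_m$, take $\lambda=d\vp$ at the points of $A$ and $\lambda=d\theta$ away from $A$. Interpolate linearly on short radial segments.

We construct a field $P$ of cooriented planes tangent to $\gm$. On these radial segments let $P=\ker d\vp$, and at the ends of $\gm$ let $P=TF$. Along $c_i$, the circle of planes tangent to $c_i$ is divided by $\pm\ker d\theta$ into two halves. They are distinguished by the direction in which the induced foliation orients $c_i$. This direction points away from $A$ on the radial segments, and towards $L$ at the ends of $\gm$.

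On $c_0$ and $c_m$ the two prescribed planes therefore lie in the same half, and we extend $P$ within that half. On each other $c_i$ they lie in opposite halves. There we let $P$ cross $+\ker d\theta$ once, transversely, and avoid $-\ker d\theta$.

The field $P$ is nowhere $-\ker\lambda$, so it gives the same framing as $F$. By an isotopy fixing $L$ and the chains, we make $F$ tangent to $P$ along each chain, and make it contain small disks $\vp=\mathrm{const}$ around the points of $\gm\cap A$. These points are now positive vertices. The arcs $c_0$ and $c_m$ are regular leaves. Each other $c_i$ consists of a positive saddle and its two incoming separatrices.

\smallskip\noindent{\bf Step 2. Closed leaves.}
Put $F$ in general position without changing it near the $\gm_j$. We remove closed leaves, and with them the local extrema of $\theta|_F$, by the usual surgery \cite[\S1]{BF}. We must check that the $\gm_j$ are not affected.

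A closed leaf bounds a disk in its page. This disk misses $L$ and the $\gm_j$, because their points are joined to $A$ within the intersection of $F$ with the page. Since $F$ is incompressible, surgery along an innermost closed leaf splits off a sphere, which we discard. The sphere misses the $\gm_j$, since they are connected to $L$. The isotopy class of $F$ does not change. (If the sphere separates components of $F$, the old and the new surface are split unions of the same pieces.)

As long as closed leaves exist, some singular leaf contains a loop through its saddle. This saddle is not on any $\gm_j$, since the saddles there have both incoming separatrices coming from vertices. If the saddle has two nested loops, take the inner one. Perform surgery on the closed leaves inside the loop, and then on the closed leaf parallel to it in a nearby page. Either the saddle is discarded, or it cancels against the new extremum. So the number of saddles drops, and eventually $F$ is tiled.

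\smallskip\noindent{\bf Step 3. Cycles.}
By step 1, the graph $G(F)$ is disjoint from the $\gm_j$. So a cycle $C\subset G(F)$ would bound a disk in $F$.

The cycle consists of sinks and of saddles with their outgoing separatrices. Hence it has an annular neighborhood that contains no other singular point, and whose boundary is crossed transversely by the leaves in the inward direction. Let $D'\subset D''$ be the disks bounded by the two boundary curves.

The disk $D'$, and the disk $D''$ with reversed orientation, are tiled Seifert surfaces of closed braids. Reversing the orientation changes the signs of all singular points. So \eqref{count} gives
\[
e_-(D')\le h_-(D')\qquad\text{and}\qquad e_+(D'')\le h_+(D'').
\]
The cycle $C$ has equally many negative vertices and negative saddles, so also $e_-(D'')\le h_-(D'')$. Thus $1=\chi(D'')\le0$, a contradiction. \qed

\section{Removing the negative vertices}\label{Sred}

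\begin{proof}[Proof of theorem \ref{thex}]
Take $F$ from proposition \ref{pforest}. Since $\slk(\bt)=\slk(w)=-\chi(F)$, equation \eqref{count} gives $e_-=h_-$. We use induction on $e_-$, for tiled surfaces with $e_-=h_-$ and with no cycle in $G(F)$.

If $e_-=0$, then $h_-=0$, and $F=F(w')$ for a positive band word $w'$ conjugate to the boundary braid.

Let $e_->0$, and let $f$ be the number of ends of $G(F)$ on $\partial F$. Suppose that all negative vertices have valence at least 2 in $G(F)$. Summing valences gives $2h_-\ge2e_-+f$. Then $f=0$ and all valences equal 2, so $G(F)$ has a cycle, which is excluded.

Hence some negative vertex $v$ has valence at most 1. By lemma \ref{lchange}(a), it is joined to exactly one negative saddle and to at least one positive saddle. Repeated use of lemma \ref{lchange}(b) leaves only one positive saddle joined to $v$, and does not change $G(F)$.

Now apply lemma \ref{lexch}. It lowers both $e_-$ and $h_-$ by one, and deletes $v$ and its edge from $G(F)$. So the hypotheses of the induction are preserved. The surface has changed by isotopy, and its boundary by braid isotopy and at most one exchange move. In particular the number of strands is still $n$.
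\end{proof}

\begin{proof}[Proof of theorem \ref{thmin}]
Let $w$ be a positive band word with closure $L$. It has maximal self-linking number. By theorem \ref{thJ}, $T(w)=T(\bt)$ for some braid $\bt$ on $b(L)$ strands. Theorem \ref{thex} gives a positive band word $w'$ on $b(L)$ strands with $F(w')$ isotopic to $F(w)$.
\end{proof}

\begin{proof}[Proof of corollary \ref{cor}]
The implication $3)\Rightarrow2)$ is clear, and $2)\Rightarrow1)$ follows from the first part of theorem \ref{thJ}. Iida and Suzuki \cite{IS} prove that a Seifert surface with transverse boundary $T$ and Euler characteristic $-\slk(T)$ is isotopic to a quasi-positive surface. With theorem \ref{thmin}, this gives $1)\Rightarrow3)$.
\end{proof}

\section{Applications of the Burau representation}\label{Sex}

\subsection{Two obstructions}

The first obstruction is an elementary case of the relation between band words and degrees in the Burau representation; compare \cite{It}.

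For $i<j$, let $a_{ij}$ be the column vector with entry $1$ at $i$, entry $-1$ at $j$, and zeros elsewhere. Define the linear form
\[
f_{ij}(x)=(x_i+\dots+x_{j-1})-t\,(x_{i+1}+\dots+x_j).
\]
Then the unreduced Burau representation $\psi$ satisfies
\begin{equation}\label{burau}
\psi(\sg_{ij})=I-a_{ij}f_{ij},\qquad \psi(\sg_{ij}^{-1})=I-t^{-1}a_{ij}f_{ij}.
\end{equation}
For $j=i+1$ these are the usual matrices. The general case follows from \eqref{band} by induction, since $\psi(\sg_j)a_{ij}=a_{i,j+1}$ and $f_{ij}\psi(\sg_j^{-1})=f_{i,j+1}$. We conclude:

\begin{lemma}\label{ltr}
If $\bt$ is conjugate to a positive band word, then $\tr\psi(\bt)\in\mathbb Z[t]$. \qed
\end{lemma}

\begin{exam}\label{ex}
Two exchange moves turn $\sg_1\sg_3\in B_4$ into $\sg_1\sg_2^4\sg_3\sg_2^{-4}$. By \eqref{burau}, the latter braid has trace
\[
2-2t-t^{-2}(1-t)^2(1+t^2)^2 ,
\]
so it is not conjugate to a positive band word. Since exchange moves preserve the transverse class \cite{BW}, they cannot be omitted from theorem \ref{thex}.
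\end{exam}

\begin{lemma}\label{llk}
If all pairwise linking numbers of a pure braid are non-zero, then no conjugate of it admits an exchange move.
\end{lemma}

\begin{proof}
Let $UV$ be pure, with $U$ and $V$ as in \S\ref{Sbr}. The permutations of $U$ and $V$ are inverse to each other, so both fix $1$ and $n$. Strand $n$ has no crossing in $U$, and strand 1 has none in $V$. Hence these two strands have linking number 0.
\end{proof}

\subsection{The proof of theorem \ref{thcx}}

Consider the 8-braid $W=\sg_{27}^{-1}\,Y\,\sg_{36}^{-1}\,Y'$, where
\begin{align*}
Y&=(\sg_{16}^2\sg_{15}^3)\ \sg_{26}\ (\sg_{14}\sg_{23})\ \sg_{37}\ (\sg_{48}^3\sg_{47}^2),\\
Y'&=(\sg_{25}^2\sg_{15}^3)\ \sg_{26}\ (\sg_{58}\sg_{67})\ \sg_{37}\ (\sg_{48}^3\sg_{38}^2).
\end{align*}
The second half of $W$ is the first half with all indices shifted by 4 modulo 8. Following the letters, one sees that $W$ is pure. We name the strands by their initial positions. Let $\bt\in B_6$ be obtained from $W$ by deleting strands 2 and 7.

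\begin{lemma}\label{lsplit}
The braid $W$ is conjugate to the split union of $\bt$ and two trivial strands.
\end{lemma}

\begin{proof}
Mark two more points on the circle: $v$ between 8 and 1, and $v'$ between 4 and 5. Join the current position of strand 2 to $v$ by a chord, and that of strand 7 to $v'$. These two strands are moved only by the six letters outside the brackets. Their positions are successively
\[
(2,7),\quad(7,2),\quad(7,6),\quad(3,6),\quad(6,3),\quad(2,3),\quad(2,7).
\]
In each state the two chords are disjoint. They also miss the chords of all letters in the bracket performed in that state.

A letter $\sg_{26}$ or $\sg_{37}$ moves one of the two strands. Its old chord, its new chord and the chord of the letter form a triangle, which misses the chord of the other strand. The path from the old position through $v$ or $v'$ to the new position runs counterclockwise around this triangle. So the letter is isotopic to the following motion. The strand retreats along its old chord, the other point of the letter moves to the vacated position, and the strand goes out along its new chord.

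For a negative letter, the two old and the two new chords form a quadrilateral, which the two strands traverse clockwise. So the letter is isotopic to the motion in which both strands retreat and then go out along their new chords.

Each outward move commutes with everything up to the next retreat of the same strand, and cancels with it. Thus $W$ is conjugate to a braid in which two strands rest at $v$ and $v'$, while the other six remain in the convex hull of the points $1,\dots,8$.
\end{proof}

\begin{lemma}\label{lsharp}
We have $\slk(\bt)=-\chi(\hat\bt)=20$.
\end{lemma}

\begin{proof}
By lemma \ref{lsplit}, $[\bt]=[W]=26$, so $\slk(\bt)=20$.

The surface $F(W)$ has 8 disks and 30 bands. It is connected and has Euler characteristic $-22$. Its boundary is the split union of $\hat\bt$ and two unknots. Perform surgeries on $F(W)$ until it misses two spheres that separate these three parts.

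Suppose the result has $r$ closed components. It has at least three other components, so at least $r+2$ surgeries were made, each raising the Euler characteristic by 2. After the closed components are discarded, the Euler characteristic is at least $-22+2(r+2)-2r=-18$. The two pieces bounded by the unknots contribute at most 2. Hence $\chi(\hat\bt)\ge-20$, and Bennequin's inequality gives equality.
\end{proof}

\begin{lemma}\label{lnoex}
No conjugate of $\bt$ admits an exchange move.
\end{lemma}

\begin{proof}
We compute the linking number of two strands by measuring how the segment between them turns, in units of $\pi/8$. A syllable $\sg_{ij}^k$ contributes $8k$ if the two strands are at $i$ and $j$. Suppose instead that the syllable moves one strand from $i$ to $j$ while the other rests. By the inscribed angle theorem, it then contributes the signed number of steps from $i$ to $j$ around the circle, on the route that avoids the resting strand. The linking number is the total divided by 16.

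For example, strands 5 and 6 give $-4-4-5+1-4-4+5-1=-16$, and strands 1 and 8 give $4+4+4+4=16$. Among the strands $1,3,4,5,6,8$ one finds
\[
\lk(3,4)=\lk(5,6)=-1,\qquad \lk(3,6)=\lk(4,5)=2,
\]
and the other eleven linking numbers equal 1. (Their total is $13=[\bt]/2$, as it must be.) Now apply lemma \ref{llk}.
\end{proof}

\begin{lemma}\label{lnoconj}
The braid $\bt$ is not conjugate to a positive band word.
\end{lemma}

\begin{proof}
By lemma \ref{lsplit}, $\tr\psi(W)=\tr\psi(\bt)+2$. Let a bar denote evaluation at $t=0$. By \eqref{burau}, the coefficient of $t^{-2}$ in $\tr\psi(W)$ is
\begin{equation}\label{coef}
\bar f_{27}\bigl(\bar\psi(Y)\,a_{36}\bigr)\cdot\bar f_{36}\bigl(\bar\psi(Y')\,a_{27}\bigr).
\end{equation}
Here $\bar\psi(\sg_{ij})x=x-(x_i+\dots+x_{j-1})a_{ij}$. This map is idempotent, so the exponents in $Y$ and $Y'$ play no role. Applying the letters from right to left, we obtain
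\[
\begin{array}{c|l||c|l}
a_{36}&(0,0,1,0,0,-1,0,0)&a_{27}&(0,1,0,0,0,0,-1,0)\\ \hline
\sg_{47}&(0,0,1,1,0,-1,-1,0)&\sg_{38}&(0,1,1,0,0,0,-1,-1)\\
\sg_{48}&(0,0,1,2,0,-1,-1,-1)&\sg_{48}&(0,1,1,1,0,0,-1,-2)\\
\sg_{37}&(0,0,-1,2,0,-1,1,-1)&\sg_{37}&(0,1,-1,1,0,0,1,-2)\\
\sg_{23}&\text{unchanged}&\sg_{67}&\text{unchanged}\\
\sg_{14}&(1,0,-1,1,0,-1,1,-1)&\sg_{58}&(0,1,-1,1,-1,0,1,-1)\\
\sg_{26}&\text{unchanged}&\sg_{26}&\text{unchanged}\\
\sg_{15}&(0,0,-1,1,1,-1,1,-1)&\sg_{15}&(-1,1,-1,1,0,0,1,-1)\\
\sg_{16}&(-1,0,-1,1,1,0,1,-1)&\sg_{25}&(-1,0,-1,1,1,0,1,-1)
\end{array}
\]
Both factors in \eqref{coef} equal 1. So $\tr\psi(\bt)\notin\mathbb Z[t]$, and lemma \ref{ltr} applies.
\end{proof}

If $T(\bt)$ were strongly quasi-positive, theorem \ref{thex} would carry $\bt$ to a positive band word by conjugations and exchange moves. Lemmas \ref{lnoex} and \ref{lnoconj} exclude this. Together with lemma \ref{lsharp}, this proves theorem \ref{thcx}. \qed

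\begin{rem}
The chords in the proof of lemma \ref{lsplit} describe the leaves at two negative vertices $v$ and $v'$ of a tiled Seifert surface of $\hat\bt$. The two negative letters give two edges between $v$ and $v'$. So the example is built on a cycle of length 2 in $G(F)$, which is the obstacle that proposition \ref{pforest} removes in the strongly quasi-positive case.
\end{rem}

Two problems are left open here. Our test for exchange moves needs a pure braid, so we do not obtain a knot in theorem \ref{thcx}. Also, that theorem does not affect the topological form of \cite[conjecture 1]{IK3}, in which the transverse class may be changed and which remains undecided when Bennequin's inequality is not exact.

\end{document}
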